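\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
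\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\tV}{\mathtt{V}}
\newcommand{\tW}{\mathtt{W}}
\newcommand{\sh}[1]{\mathcal{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Gan--Gross--Prasad periods and vanishing of Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-zero Gan--Gross--Prasad period on a totally definite pair $\U(n)\times\U(n+1)$, or $\SO(n)\times\SO(n+1)$ with non-trivial discriminant, forces the Bloch--Kato Selmer group of the tensor product to vanish. The weights and the prime $p$ are arbitrary. The hypotheses concern the $p$-adic Galois image, and nothing is assumed about residual representations.
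\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
According to Bloch and Kato, the Selmer group of a motive should vanish when its central $L$-value does not. Many central values are squares of automorphic periods, so a non-zero period ought to kill a Selmer group.

Cai--Fan--Lai \cite{CFL} showed that harmonic analysis on a spherical variety turns its special cycles into an Euler system. The resulting bound on the Selmer group starts from the non-vanishing of an \'etale class, which cannot at present be read off from a complex $L$-function. For groups compact at infinity, the period itself is available as input. To use it, one needs cycles on auxiliary Shimura varieties with bad reduction, and a reciprocity law for their ramification. Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} proved such a law for $\U(n)\times\U(n+1)$, in minimal weight and under a list of conditions on the residual representations. It rests on arithmetic level raising, and hence on an $R=\mathbb T$ theorem.

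Here we prove a reciprocity law without level raising. It comes down to the Satake transforms of three Hecke operators. The argument works at every prime, in every weight, and for orthogonal groups.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l|l}
Group & Weight & Primes & Attribution\\ \hline
$\SO(3)\times\SO(4)$, Asai case & minimal & residual conditions & Liu \cite{YLiu}\\ \hline
$\U(n)\times\U(n+1)$ & minimal & residual conditions & \cite{LTXZZ}\\ \hline\hline
$\U(n)\times\U(n+1)$ & any & no residual condition & Theorem~\ref{thm:main}\\ \hline
$\SO(n)\times\SO(n+1)$ & any & no residual condition & Theorem~\ref{thm:main}
\end{tabular}
\caption{Definite periods which kill the Selmer group of a tensor product}
\end{table}

\subsection{Main result}
Let $F\neq\Q$ be a totally real field. Let $\tW\subseteq\tV$ be totally positive definite spaces of dimensions $n$ and $n+1$, of one of the following two kinds.
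\begin{enumerate}
\item[(U)] They are Hermitian for a CM extension $E/F$, and $n\geq2$. Put $F'=E$.
\item[(O)] They are quadratic, $n\geq3$, and the signed discriminant of the even-dimensional one defines a quadratic field extension $E/F$. Put $F'=F$.
\end{enumerate}
Write $\{\tW,\tV\}=\{\tV_0,\tV_1\}$, where $\dim\tV_0$ is $2r$ in case (U) and $2r+1$ in case (O). Let $\bG_0,\bG_1,\bH$ be the unitary or special orthogonal groups of $\tV_0,\tV_1,\tW$.

Let $\pi_0\boxtimes\pi_1$ be an automorphic representation of $\bG_0\times\bG_1$. Let $p$ be any prime, and let $L/\Q_p$ be a large finite extension with integers $\Or$. Denote by $\rho_0,\rho_1$ the standard representations of $\Gal_{F'}$ over $L$ attached to $\pi_0,\pi_1$, twisted to have weights $-1$ and $0$. Put $V=\rho_0\otimes\rho_1$.

We say that $\rho_0$ has \emph{large monodromy} if the Zariski closure of its image contains $\Sp_{2r}$. For $\rho_1$, we ask instead for the special linear group in case (U) and the special orthogonal group in case (O).

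\begin{assumption}\label{ass}
\begin{enumerate}
\item $\rho_0$ and $\rho_1$ are absolutely irreducible.
\item $\rho_1$ exists, is de Rham, and is pure at every finite place.
\item Either $\rho_0$ and $\rho_1$ have large monodromy, or Kottwitz's conjecture holds in the form stated in \S\ref{ss:Isotypic}.
\end{enumerate}
\end{assumption}

\begin{definition}
For $\gamma\in\Gal_F-\Gal_E$, put $\gamma'=\gamma^{[F':F]}$. Call $\gamma$ \emph{admissible} if $1$ is an eigenvalue of $\rho_0(\gamma')$ and a simple root of the characteristic polynomial of $\gamma'$ on $V$.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose Assumption~\ref{ass} holds and the $\bH$-period is non-zero on $\pi_0\boxtimes\pi_1$. Let $R$ be an irreducible summand of $\Ind_{F'}^FV$ in which some admissible element has a non-zero fixed vector. Then $\h^1_f(F,R)=0$.

In particular, if $\Ind_{F'}^FV$ is irreducible and an admissible element exists, then
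\[
\h^1_f(F',\rho_0\otimes\rho_1)=0.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Admissibility plays the role of the usual Euler system hypothesis $\dim V/(\sigma-1)V=1$.
\item Assumption~\ref{ass}(2) is a theorem in case (U). It is also one in case (O) when the Hodge--Tate weights of $\rho_1$ are distinct \cite{Shin,Car}.
\item Kottwitz's conjecture is likewise assumed in \cite{CFL} and \cite{LTXZZ}. We need it only for small monodromy.
\item We use the endoscopic classification \cite{Art,Mok,KMSW,Ish,Shin}, and so inherit its reliance on the twisted weighted fundamental lemma.
\end{enumerate}
\end{remark}

\subsection{Example: open image}
In case (O), suppose that $\rho_0,\rho_1$ are defined over $\Q_p$ and that their joint image is Zariski dense, hence open, in $\mathrm{GSp}_{2r}\times\mathrm O(\rho_1)$. Suppose that $E$ is CM, which is automatic if $\dim\tV_1\equiv2\pmod 4$, or that $E$ is not contained in the field cut out by $\rho_0$. Accordingly, take $\gamma_0\notin\Gal_E$ to be a complex conjugation or an element of $\ker\rho_0$. Then $\rho_0(\gamma_0)$ lies in a split maximal torus and has the eigenvalue $1$. A generic small perturbation of $\gamma_0$ with these two properties is admissible.

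In case (U), suppose that $r\geq3$ and the joint image contains an open subgroup of $\SL(\rho_0)\times\SL(\rho_1)$. Let $c$ be a complex conjugation and $\varepsilon$ the cyclotomic character. By \cite{BC}, $\rho_0(cgc)=\varepsilon(g)J\rho_0(g)^{-t}J^{-1}$ for a symmetric form $J$, which is isotropic since $2r\geq5$. Choose $g$ near $1$ with $\varepsilon(g)\neq1$, such that $\rho_0(g)$ is a scalar times an element of $\SO(J)$ having the eigenvalues $\varepsilon(g)^{\pm1/2}$. If $g$ is otherwise generic, then $cg$ is admissible.

In both situations the monodromy is large and $\Ind_{F'}^FV$ is irreducible. The prime $p$ may be $2$, and the residual representations may be trivial.

\subsection{Idea of proof}
Choose a prime $\ell$ whose Frobenius is close to an admissible element. Changing the spaces at $\ell$ and at one real place gives Shimura varieties $Y_0$ and $Y_1$, and a diagonal cycle on $Y_0\times Y_1$. As in the work of Bertolini--Darmon \cite{BD}, the task is to show that its Abel--Jacobi class stays highly ramified at $\ell$ after reduction modulo the Hecke ideal of $\pi_0$. This takes two steps.

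\subsubsection{Linking pairing}
One needs a Hecke eigenfunctional on the ramified part of the cohomology of $Y_0$. Level raising obtains it by determining that module. But a single torsion eigenclass already gives one.

\begin{observation}[Proposition~\ref{prop:Reciprocity}]
Weight the supersingular components of $Y_0$ by a form in $\pi_0$, and cut them by the Hodge bundle. The result is an integral Hecke eigenclass which is torsion on the generic fibre. Linking with it is an eigenfunctional, whose value on the diagonal cycle is a multiple of the period.
\end{observation}

\subsubsection{Local harmonic analysis}
Up to a factor $2$, the multiple is the eigenvalue of $\mathsf A\mathsf D/\mathsf B$, where $\mathsf A,\mathsf B,\mathsf D$ are spherical Hecke operators at $\ell$ built from intersection numbers.

\begin{observation}[Proposition~\ref{prop:Satake}]
The eigenvalue of $\mathsf B$ is the central Euler factor $\det(1-\rho_0(\mathrm{Frob}_\ell))$, up to a unit. It tends to $0$ as $\mathrm{Frob}_\ell$ approaches an admissible element, while those of $\mathsf A$ and $\mathsf D$ have non-zero limits.
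\end{observation}

The ramification therefore grows without bound. All other losses are bounded independently of $\ell$, which is why residual hypotheses are unnecessary.

\subsection{Arithmetic applications}
\begin{cor}\label{cor:BK}
Let $E/F$ be a CM extension with $F\neq\Q$, and let $n\geq2$. Let $\Pi_n,\Pi_{n+1}$ be regular algebraic conjugate self-dual cuspidal representations of $\GL_n(\A_E),\GL_{n+1}(\A_E)$. Suppose their weights interlace: the corresponding representations of the compact unitary groups admit an invariant pairing. Suppose Assumption~\ref{ass} holds, and every irreducible summand of $\Ind_E^FV$ has a non-zero vector fixed by an admissible element. Then
\[
L(\tfrac12,\Pi_n\times\Pi_{n+1})\neq0\implies\h^1_f(E,V)=0.
\]
\end{cor}
\begin{proof}
By \cite{BPLZZ}, the representations descend to a pair of unitary groups with non-zero period. The pair is totally definite by the archimedean local Gan--Gross--Prasad theorem \cite{BP}.
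\end{proof}

The next statement is proved in \cite{LTXZZ} for all but finitely many $p$.

\begin{cor}
Let $E/F$ and $n$ be as above, and assume Kottwitz's conjecture. Let $A,A'$ be modular elliptic curves over $F$ which are non-CM and not isogenous over $\bar F$. If $L(n,\Sym^{n-1}A_E\times\Sym^nA'_E)\neq0$, then for \emph{every} prime $p$,
\[
\h^1_f\big(E,\Sym^{n-1}V_pA\otimes\Sym^nV_pA'(1-n)\big)=0.
\]
\end{cor}
\begin{proof}
The symmetric powers are automorphic \cite{NTSym}. The representation $V$ extends to $\Gal_F$, and $\Ind_E^FV$ is the sum of its two extensions. Use eigenbases of a complex conjugation $c$. By the open image theorem for pairs of curves \cite{Serre}, we can find $g\in\Gal_E$ acting as $\diag(1,x)$ or $\diag(x,1)$ on the curve with the odd power, and as $\diag(xy,y^{-1})$ on the other. Here $x,y\in\Z_p^\times$ are close to $1$ and multiplicatively independent. Both elements $cg$ are admissible. They act by opposite signs on the lines fixed by their squares, so together they cover both extensions.
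\end{proof}

\subsection{Related works}
\subsubsection{Level raising approach}
The overall plan is that of \cite{BD,YLiu,LTXZZ}. Our hypothesis on $\gamma$ differs in nature from the residual ones in \cite{LTXZZ}, so neither theorem formally contains the other. For Shimura curves, Nekov\'a\v r \cite{NekLR} treated all primes by allowing bounded errors. Peng \cite{PengBK} and Corato-Zanarella \cite{CZ} proved rank zero theorems for standard $L$-functions. In \cite{PengFS}, Peng announces Kolyvagin-type theorems for orthogonal groups, using his torsion vanishing theorem for large $p$. We have not seen that work.

\subsubsection{Sources of the ingredients}
The operator $\mathsf D$ is the intersection matrix of Xiao--Zhu \cite{XZ}. In case (U), identities equivalent to Proposition~\ref{prop:Satake} appear in the appendices of \cite{LTXZZ}; we give a uniform derivation. Computing a linking pairing by intersection numbers generalizes the description of Grothendieck's pairing in \cite{BL}. Lemma~\ref{lem:Torsion} is a quantitative form of an argument of Koshikawa \cite{Kos}. Lemma~\ref{lem:Isotypic} follows Nekov\'a\v r \cite{NekES}. Our treatment of the places above $p$ follows Newton--Thorne \cite{NTAd}.

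\subsubsection{Removing conditions}
We exclude $F=\Q$ so that the Shimura varieties are compact. We do not treat trivial discriminant in case (O), where both $Y_0$ and $Y_1$ would have bad reduction. To replace the period by the $L$-value in case (O), one needs the global Gross--Prasad conjecture; see \cite{MW} for progress.

\section{Nearby Shimura varieties}
\subsection{Notations}\label{ss:Notation}
If $\tV_1=\tV$, write $\tV_+=\tV_1=\tV_0\oplus\langle u_+\rangle$. If $\tV_1=\tW$, write $\tV_-=\tV_1$ and $\tV_0=\tV_-\oplus\langle u_-\rangle$, and choose an auxiliary totally positive definite space $\tV_+=\tV_0\oplus\langle u_+\rangle$. Let $\bG_\pm$ be the corresponding groups.

Let $E_+$ be $E$ in case (U) and the discriminant field of $\tV_+$ in case (O). If $\tV_+$ is auxiliary in case (O), we choose it so that $E_+$ is not contained in the field cut out by $\rho_0,\rho_1,\varepsilon$. Thus we may always assume that a given admissible element is non-trivial on $E_+$.

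Fix neat levels $K_-\subseteq K_0\subseteq K_+$. Let $S$ be the set of places above a finite set of places of $\Q$ containing $2,p,\infty$, outside which all data are unramified and $u_\pm$ have unit norm. Let $\LL_i$ be an $\Or$-local system for the weight of $\pi_i$, and let $\sh A(\LL_i)$ be its space of sections on the finite set $\bG_i(F)\backslash\bG_i(\A_F^\infty)/K_i$. The hypothesis on the period gives an $\bH$-invariant pairing $\LL_0\otimes\LL_1\to\Or$ and eigenforms $\varphi_i\in\sh A(\LL_i)$ with
\[
\sh P:=\sum_{h\in\bH(F)\backslash\bH(\A_F^\infty)/K_{\bH}}(\varphi_0(h),\varphi_1(h))\neq0.
\]
Let $\theta_i$ be the system of eigenvalues of $\varphi_i$.

An \emph{auxiliary prime} is a place $\ell\notin S$ of degree one over $\Q$, inert in $E$ and $E_+$, and of large residue characteristic, also written $\ell$. We attach to it the following constants.
\[
\begin{array}{c|cccc}
&q&m&e&\nu\\ \hline
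\text{(U)}&\ell^2&\ell+1&\frac12&1\\
\text{(O)}&\ell&2&1&2
\end{array}
\]
Note that $m-1=q^{1-e}$. Let $\phi\in\Gal_{F'}$ be an arithmetic Frobenius at $\ell$, and let $I_\ell$ be the inertia group. A quantity is \emph{bounded} if it is so independently of $\ell$.

A \emph{Hecke operator} is a spherical one away from $S$ and the residue characteristic $\ell$, unless it is said to be at $\ell$. In case (O), we take it invariant under the full orthogonal group. On cohomology with coefficients in the dual $\LL_i^*$, Hecke operators act by transposes.

Change the invariant of each space at $\ell$. At one real place, change its signature to $(*,1)$ in case (U) and $(*,2)$ in case (O). This gives projective Shimura varieties of abelian type
\[
Y_-\to Y_0\to Y_+
\]
over $F'$, of dimensions $2r-2$, $2r-1$, $2r$. We keep the levels away from $\ell$. At $\ell$, multiply the forms by $\ell$. The new spaces indexed by $\pm$ then contain unimodular lattices. We choose these so that the larger contains $u_\pm$ and has the smaller as a summand, and we use the stabilizers of the larger lattice as levels.

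Write $\dim Y_1=2s$. As $\ell$ varies, $(Y_1,\LL_1)$ with its Hecke action falls into finitely many isomorphism classes. Indeed, if $\ell/\ell'$ has a totally positive generator which is a square at the places in $S$, then scaling by it identifies the two spaces.

\subsection{Galois representations}
The Eichler--Shimura relation says that, at almost every place, Frobenius on $\h^*(\bar Y_i,\LL_i)_L$ is killed by the Hecke polynomial (\cite{Wu}, \cite[\S5.6]{DHKZ}). We normalize $\rho_0$ and $\rho_1$ to match these polynomials for $\LL_0(r)$ and $\LL_1(s)$. The opposite convention in case (U) conjugates both, which does not affect the theorem.

\begin{prop}\label{prop:Galois}
Each system of eigenvalues $\Pi$ in $\h^*(\bar Y_0,\LL_0)_{\bar L}$ has a semisimple $2r$-dimensional Galois representation $\rho_\Pi$, matching the Hecke polynomials at almost all places. If $\rho_\Pi$ is irreducible, the following hold.
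\begin{enumerate}
\item It is pure of weight $-1$ at all finite places, and unramified outside $S\cup\{\ell\}$.
\item Above $p$, it has bounded Hodge--Tate weights and becomes semistable over an extension independent of $\ell$ and $\Pi$.
\item In case (O), $\rho_\Pi(\phi)$ has the eigenvalues $1,q$ or $-1,-q$. In case (U), $\det\rho_\Pi|_{I_\ell}$ has order dividing $m$, and if it is trivial then $\rho_\Pi(\phi)$ has the eigenvalues $1,q$.
\end{enumerate}
\end{prop}
\begin{proof}
Existence is \cite{Shin}. If $\rho_\Pi$ is irreducible, the transfer to $\GL_{2r}$ is cuspidal. It is then compatible with the local Langlands correspondence everywhere \cite{KMSW,Ish}, and $\rho_\Pi$ is pure and compatible with it \cite{Car}. This gives (1).

Semisimple local parameters depend only on the cuspidal support (see \cite{DHKZ}). A fixed level allows finitely many Bernstein components, so (2) follows.

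The level at $\ell$ is parahoric in case (O). In case (U), its product with the centre is a parahoric in which it has index $m$, and $\det\rho_\Pi|_{I_\ell}$ records the central character. So in the situations of (3), the local component is a constituent of an unramified principal series. The minimal Levi has an anisotropic factor $\SO(3)$ or $\U(2)$, whose unramified characters contribute the stated eigenvalues.
\end{proof}

Since $\rho_0$ is unramified and pure at $\ell$, part (3) gives
\begin{equation}\label{eqn:Absent}
\theta_0\text{ does not occur in }\h^*(\bar Y_0,\LL_0)_L.
\end{equation}
The same references show that any automorphic representation of the definite group $\bG_0$ with eigenvalues $\theta_0$ has the parameter of $\pi_{0,\ell}$ at $\ell$.

\subsection{Torsion}
\begin{lemma}\label{lem:Torsion}
For $i=0,1$, there is a Hecke operator $\Delta_i$, independent of $\ell$, with $\theta_i(\Delta_i)\neq0$, which kills $\h^j(\bar Y_i,\LL_i^*)$ for $j\neq\dim Y_i$ and kills the torsion in the middle degree.
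\end{lemma}
\begin{proof}
If $\theta_1$ occurred outside the middle degree, hard Lefschetz would give Frobenius eigenvalues of two different weights. By the Eichler--Shimura relation, this contradicts the purity of $\rho_1$. There are finitely many $Y_1$, so $\Delta_1$ exists.

For $i=0$, put $d=2r-1$. Fix a rational prime $v$, prime to $S$ and totally split in $E$, and a place of $F'$ above it. The group at that place is split. Let $\alpha_1,\dots,\alpha_{2r}$ be the eigenvalues of a Frobenius element on the standard representation of the dual group. Let $\tau$ generate tame inertia, and put $N=v^{(2r)!}-1$. Consider the excursion operator
\[
\mathfrak f=\prod_{a=0}^{2r-1}\Big(\sum_{j=0}^{N-1}\tr\tau^j-aN\Big)\cdot\prod_{a\neq b}(1-v\alpha_a/\alpha_b).
\]
By \cite[Chapter IX]{FS}, it acts on sheaves on $\mathrm{Bun}_G$ and commutes with Hecke functors. Only the direct factor with trivial wild inertia contributes at hyperspecial level, so we restrict to it. The first factor of $\mathfrak f$ vanishes on ramified tame semisimple parameters. On the cohomology of $\bar Y_0$, the operator $\mathfrak f$ acts as a spherical Hecke operator, and $\theta_0(\mathfrak f)\neq0$ by purity.

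Let $b$ index a non-ordinary Newton stratum. Then $J_b$ has as a factor the group of units of a non-commutative division algebra, or a non-split odd orthogonal group. By compatibility with the classical correspondence \cite{HKW,PengFS}, an unramified Fargues--Scholze parameter of $J_b$ has two eigenvalues with ratio $v$. So $\mathfrak f$ vanishes on all irreducible representations of $J_b$ in characteristic zero. Its image in the integral Bernstein centre of $J_b$ is therefore zero.

We use the Mantovan filtration on $R\Gamma(\bar Y_0,\Or/p^t)$ from \cite[\S\S5.3--5.4]{DHKZ}. Its piece indexed by $b$ is obtained by a Hecke functor from a complex of $J_b$-modules in degrees $[0,2d]$. Hence $\mathfrak f^{2d+1}$ kills the cohomology of each non-ordinary piece. The ordinary piece is the cohomology of the ordinary locus of the smooth special fibre. That locus is affine, so it has no cohomology above degree $d$.

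Thus a fixed power of $\mathfrak f$ kills $\h^j(\bar Y_0,\Or/p^t)$ for $j>d$, for all $t$ and all levels away from $v$. The operator equals its transpose, so duality gives the same for $j<d$. Apply Hochschild--Serre to a cover trivializing the coefficients, and then duality again. This gives the statement for $\LL_0/p^t$ and $\LL_0^*/p^t$, with a larger fixed power. Finally, pass to the limit, noting that torsion in degree $d$ comes from $\h^{d-1}(\bar Y_0,\LL_0^*/p^t)$.
\end{proof}

\subsection{Isotypic components}\label{ss:Isotypic}
By \emph{Kottwitz's conjecture} we mean the following statement, for all auxiliary $\ell$. If $\rho_\Pi$ is irreducible, the $\Pi$-eigenspace of $\h^{2r-1}(\bar Y_0,\LL_0(r))_{\bar L}$ is a direct sum of copies of $\rho_\Pi$. Likewise, the $\theta_1$-eigenspace of $\h^{2s}(\bar Y_1,\LL_1(s))_L$ is a direct sum of copies of $\rho_1$. The Hecke actions are semisimple by Matsushima's formula.

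\begin{lemma}\label{lem:Isotypic}
This holds for every eigenspace whose representation $\rho$ has large monodromy.
\end{lemma}
\begin{proof}
Let $M$ be the eigenspace, and let $\sh G$ be the Zariski closure of the Galois image in $\GL(\rho)\times\GL(M)$. By the Eichler--Shimura relation, each $g\in\sh G$ satisfies on $M$ the characteristic polynomial of $\rho(g)$. So $\sh K=\ker(\rho|_{\sh G})$ is unipotent, and the weights of a maximal torus on $M$ are weights of $\rho$.

The weights of $\mathrm{Lie}\,\sh K\subseteq\End M$ then lie in the root lattice. If $\sh K\neq1$, some $u\neq1$ in $\sh K$ therefore centralizes the torus. For generic $t$ in the torus, $tu$ satisfies a separable polynomial, which is absurd. So $\sh K=1$.

Since $\rho$ is minuscule, $M=\rho\otimes A$ for a representation $A$ of $\pi_0(\sh G)$. An eigenvalue of $A(g)$ preserves the spectrum of $\rho(gh)$ under multiplication, for every $h\in\sh G^\circ$. For generic $h$ this forces it to be $1$. This includes the outer component of an orthogonal group of dimension at least $4$, where the generic spectrum is $\{1,-1,\alpha_i^{\pm1}\}$.
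\end{proof}

\section{Local computations}
\subsection{Rapoport--Zink spaces}\label{ss:RZ}
Let $\sh N_+$ be the basic Rapoport--Zink space of $Y_+$ over $\breve\Z_\ell$. It is formally smooth of relative dimension $2r$, and $\bG_+(F_\ell)$ acts on it. It has $\nu$ connected components. In case (O), they are swapped by the elements whose spinor norm has odd valuation.

Its space of special homomorphisms is $\tV_{+,\ell}$ with the form multiplied by $\ell$. The words \emph{integral} and \emph{unimodular}, and the dual $\Lambda^\vee$, refer to this rescaled form. The word \emph{self-dual} refers to the original form. We use the following facts \cite{VW,KR,HP,LiZhu,LZU,LZO}.
\begin{enumerate}
\item[(a)] A non-zero vector $x$ defines a Cartier divisor $\sh Z(x)$ with normal bundle $\omega^{-1}$, where $\omega$ is the Hodge line bundle. A lattice $\Lambda$ defines the intersection $\sh Z(\Lambda)$ of the divisors of any set of generators. It is empty unless $\Lambda$ is integral.
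\item[(b)] If $\Lambda\subseteq\Lambda^\vee\subseteq\ell^{-1}\Lambda$, then $\sh Z(\Lambda)$ is smooth and projective over $\bar{\mathbb F}_\ell$. Its dimension is the Witt index of $\Lambda^\vee/\Lambda$. It has one connected component in each component of $\sh N_+$. The self-dual lattices give the irreducible components of the reduced locus.
\item[(c)] On a component of such a $\sh Z(\Lambda)$, the divisor classes in rational cohomology are spanned by the $\sh Z(\Lambda')$, with $\Lambda'/\Lambda$ an isotropic line in $\Lambda^\vee/\Lambda$. If the component is a curve, then $\omega$ has degree $q-1$ on it.
\end{enumerate}

Put $\sh N_0=\sh Z(u_+)$. When $\tV_-$ is present, the plane spanned by $u_\pm$ is split at $\ell$. It contains an isotropic vector $u'=(u_-+\lambda u_+)/\ell$ with $\lambda$ a unit. The lattice $\langle u_+,u'\rangle$ is unimodular, so $\sh N_-=\sh Z(u_+)\cap\sh Z(u')$ is the Rapoport--Zink space of $Y_-$.

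For a self-dual lattice $\Lambda$ in $\tV_{i,\ell}$, let $Z_\Lambda\subseteq\sh N_i$ be
\[
\sh Z(\Lambda),\qquad\sh Z(\Lambda\oplus\langle u_+\rangle),\qquad\sh Z(\Lambda\oplus\langle u_+,u'\rangle)
\]
for $i=+,0,-$ respectively. The dimensions are $r,r,r-1$. For $\Lambda\subseteq\tV_{0,\ell}$, fact (a) gives the scheme-theoretic identity
\begin{equation}\label{eqn:Restrict}
Z_\Lambda\cap\sh N_-=\begin{cases}Z_{\Lambda\cap\tV_-}&\text{if }u_-\in\Lambda,\\ \emptyset&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Integral models}
Let $\sh Y_\pm$ be the canonical smooth models over $\breve\Z_\ell$, and let $\sh Y_0$ be the normalization of $\sh Y_+$ in $Y_0$. The next proposition assembles known results.

\begin{prop}\label{prop:Models}
\begin{enumerate}
\item The completion of $\sh Y_i$ along its basic locus is $\bG_i(F)\backslash\sh N_i\times\bG_i(\A_F^{\ell\infty})/K_i^\ell$, compatibly with $i$ and with the Hecke action.
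\item $\sh Y_0$ is regular, and smooth outside a finite subset $\Sigma$ of the basic locus. The singular points of the special fibre of $\sh N_0$ are those of $\sh Z(\Lambda\oplus\langle u_+\rangle)$, for $\Lambda$ maximal integral in $\tV_{0,\ell}$.
\item At $x\in\Sigma$, the projective tangent cone of the special fibre is a smooth hypersurface $D_x\subseteq\PP^{2r-1}$ of degree $m$.
\item $\bG_0(F_\ell)$ permutes the singular points transitively, with parahoric stabilizers $K_x$. The primitive middle cohomology $\Omega_x$ of $D_x$ is an irreducible representation of $K_x$ with an Iwahori-fixed vector. It occurs $\nu$ times in each unramified principal series.
\end{enumerate}
\end{prop}
\begin{proof}
For $\sh Y_\pm$, see \cite{Kis,Shen}. For $\sh Y_0$, pass to the Hodge type covers of \cite{RSZ,PengFS}. Since $F_\ell=\Q_\ell$, deformations of a point are governed by the same unitary or Kuga--Satake $\ell$-divisible groups as for $F=\Q$. Over $Y_0$, the vector $u_+$ gives a special homomorphism of valuation one. It extends to $\sh Y_0$ by Tate's theorem.

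Consider the locus in a deformation space to which $u_+$ lifts. By Grothendieck--Messing theory, it is smooth unless $u_+/\ell$ lies in the overlattice of colength one of the crystalline lattice defined by the Hodge filtration. That overlattice also contains a Frobenius translate of the crystalline lattice. In the singular case, it is generated over either by $u_+/\ell$, so it is Frobenius stable and the point is basic.

At basic points the locus is a completion of $\sh Z(u_+)$. In case (O), its local model is the quadric of a lattice whose discriminant has valuation one \cite{MP}. This gives (2) and (3) locally. In case (U), it is regular, and has a modification which is a degree $\ell+1$ cover of the semistable almost self-dual model, totally ramified along its components $\PP^{2r-1}$ \cite{LRZ}. The exceptional divisors have normal bundle $\Or(-1)$, so this is the ordinary blow-up at the listed points. They meet the other components in Fermat hypersurfaces of degree $\ell+1$ \cite[\S5]{LTXZZ}.

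In all cases the locus is normal. The completion of $\sh Y_0$ is finite over it with the same generic fibre, hence equal to it, as in \cite{MP}. Witt's theorem then gives (1).

For (4), maximal lattices are conjugate. In case (U), $K_x$ is hyperspecial and $\Omega_x$ is the Tate--Thompson representation, whose Borel invariants form a line \cite[Appendix C]{LTXZZ}. In case (O), the stabilizer of $\Lambda$ swaps the two points above it, and $K_x$ has reductive quotient the split $\SO_{2r}$. It acts trivially on the line $\Omega_x$. The multiplicity is the index $2$ of the Weyl group of $\mathrm D_r$ in that of $\mathrm B_r$.
\end{proof}

For a lisse sheaf $\LL$ on $\sh Y_0$, let $\sh V(\LL)$ be the degree $2r$ cohomology of $\LL(r)$ with support in the special fibre. By regularity, this is the homology of the special fibre in degree $2r$. We have a map and a rationally perfect pairing
\[
\iota:\sh V(\LL)\to\h^{2r}(\sh Y_0,\LL(r)),\qquad\langle\,,\rangle:\sh V(\LL)\times\h^{2r}(\sh Y_0,\LL^*(r))\to\Or.
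\]

\begin{lemma}\label{lem:Node}
There is a Hecke-equivariant map $f=(f_x):\sh V(\LL)_L\to\bigoplus_{x\in\Sigma}\Omega_x\otimes\LL_x$ with
\[
\langle A,\iota A'\rangle=-m\sum_{x\in\Sigma}f_x(A)\cdot f_x(A').
\]
For a smooth $r$-dimensional subvariety $Z$ through $x$, the class $f_x(Z)$ is the primitive part of $[\PP(T_xZ)]$.
\end{lemma}
\begin{proof}
Blow up $\Sigma$. The special fibre becomes $\tilde Y+m\sum P_x$, with $\tilde Y$ smooth, $P_x\simeq\PP^{2r-1}$ and $\tilde Y\cap P_x=D_x$. As $D_x$ has no odd cohomology, the pullback of $A$ is a sum of classes $\alpha\in\h^{2r-2}(\tilde Y)$ and $\beta_x\in\h^{2r-2}(P_x)$. The special fibre is a principal divisor, so $\tilde Y$ and $P_x$ have normal classes $-m\sum D_x$ and $-D_x/m$. Hence
\[
\langle A,\iota A'\rangle=-\frac1m\sum_x\int_{D_x}(m\alpha-\beta_x)(m\alpha'-\beta'_x).
\]
A pullback is orthogonal to all classes on $P_x$. So $(m\alpha-\beta_x)|_{D_x}$ is primitive, and we define $f_x(A)$ as the primitive part of $\alpha|_{D_x}$.
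\end{proof}

\subsection{Intersection numbers}
Put
\[
h_k=\prod_{i=1}^k(q^i-1),\qquad w_k=\prod_{i=0}^{k-1}(1+q^{i+e}).
\]
Let $Z$ be a $k$-dimensional component of a variety $\sh Z(\Lambda)$ as in (b). Let $N_Z$ be its normal bundle in the special fibre of $\sh N_+$. Define a virtual bundle of rank $k$ and two integers by
\[
\sh E_Z=N_Z-2(r-k)\omega^{-1},\qquad d_k=\int_Zc_k(\sh E_Z),\qquad b_k=\int_Zc_k(\sh E_Z\otimes\omega).
\]

\begin{lemma}\label{lem:Numbers}
Suppose components of $Z_\Lambda$ and $Z_{\Lambda'}$ in $\sh N_i$ meet in dimension $k$.
\begin{enumerate}
\item If $i=\pm$, their intersection number in the special fibre is $d_k$.
\item If $i=0$, their intersection number in $\sh N_0$ is $b_k$. In the smooth locus of the special fibre, the class $c_1(\omega)$ on one of them meets the other with multiplicity $b_k-d_k$.
\end{enumerate}
Moreover, $b_0=d_0=1$, and for $k\geq1$,
\begin{equation}\label{eqn:Recursion}
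b_k=(1-m)^kw_k,\qquad d_k+(q^k-1)d_{k-1}=b_k.
\end{equation}
\end{lemma}
In (2), $c_1(\omega)$ is viewed as a compactly supported class on the complement of the finitely many singular points.
\begin{proof}
The intersection $Z$ is cut out in each component by special divisors, as many as its codimension. So the excess bundle is $\sh E_Z$ in (1). In (2), it is $\sh E_Z+1-\omega^{-1}$ on $\sh N_0$, and $\sh E_Z-\omega^{-1}$ on the smooth locus of the special fibre. Both parts follow, since $c_k(\sh E_Z\otimes\omega)=\sum_ic_i(\sh E_Z)\omega^{k-i}$.

Every $Z$ is a translate of one occurring in (2). The singular points on it correspond to maximal isotropic subspaces of a finite space of Witt index $k$, and there are $w_k$ of them. At each, the two components define linear subspaces of $D_x$ meeting in $\PP^{k-1}$. Their intersection number is the coefficient of $t^{k-1}$ in $(1+t)^k/(1+mt)$, namely $(1-(1-m)^k)/m$. Passing to primitive parts subtracts $1/m$. Lemma~\ref{lem:Node} now gives the formula for $b_k$.

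Write $Z\subseteq\sh Z(\Lambda'')$. The divisors $Z'$ in (c) are indexed by the
\[
(q^k-1)(q^{k+e}+1)/(q-1)
\]
isotropic lines of $\Lambda''^\vee/\Lambda''$. These are permuted transitively, so $c_1(\omega)=a\sum[Z']$ for a constant $a$. Restrict to the curve in $Z$ defined by an isotropic subspace $U$ of dimension $k-1$. A line in $U$ contributes $1-q$, any other isotropic line in $U^\perp$ contributes $1$, and the rest contribute $0$. Thus
\[
q-1=a\big(1-q^{k-1}+q^{k-1}(q^{1+e}+1)\big)=a(q^{k+e}+1).
\]
So the coefficients of the $[Z']$ in $c_1(\omega)$ add up to $q^k-1$.

Finally, $\sh M_Z=\sh E_Z\otimes\omega$ restricts to $\sh M_{Z'}+1$. Separating the term $i=k$ in $d_k=\sum_i\int_Zc_i(\sh M_Z)(-\omega)^{k-i}$ gives the recursion.
\end{proof}

\subsection{Satake transforms}
Two self-dual lattices have \emph{distance} $j$ if $\Lambda/(\Lambda\cap\Lambda')\simeq\mathbb F_q^j$. Let $\mathsf T_j$ be the corresponding Hecke operator at $\ell$. By (a) and (b), $Z_\Lambda$ meets $Z_{\Lambda'}$ exactly when the lattices have some distance $j$, and then in codimension $j$. The intersection matrices are therefore
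\[
\mathsf B=\sum_{j=0}^rb_{r-j}\mathsf T_j,\quad\mathsf A=\sum_{j=0}^r(b_{r-j}-d_{r-j})\mathsf T_j\quad\text{on }\bG_0,\qquad\mathsf D=\sum_{j=0}^sd_{s-j}\mathsf T_j\quad\text{on }\bG_1.
\]
Write $x_i=\alpha_i+\alpha_i^{-1}$, where the $\alpha_i$ are the Satake parameters. The characteristic polynomial of $\rho_0(\phi)$ is $\prod(X^2-q^{1/2}x_iX+q)$. That of $\rho_1(\phi)$ is $(X^\nu-1)\prod(X^2-x_iX+1)$. Put $x_0=q^{1/2}+q^{-1/2}$.

\begin{prop}\label{prop:Satake}
The Satake transforms are
\[
\hat{\mathsf B}=q^{\frac{r^2}2}\prod_{i=1}^r(x_i-x_0),\quad
\hat{\mathsf A}=q^{\frac{r^2-1}2}(q-1)\sum_{j=1}^r\prod_{i\neq j}(x_i-x_0),\quad
\hat{\mathsf D}=q^{\frac{s(s+1)}2}\prod_{i=1}^s(x_i-2).
\]
\end{prop}
\begin{proof}
Let the Witt index $N$ vary in each of the two families. Put $\kappa=\frac12$ for that of $\bG_0$ and $\kappa=1$ for that of $\bG_1$. The transform of $\mathsf T_j$ is symmetric and of degree at most one in each $x_i$. Lattices at distance $j$ containing $\ell^{-1}$ times a fixed primitive isotropic vector correspond to lattices at distance $j-1$ in Witt index $N-1$. So the coefficient of $x_N$ is $q^{N-1+\kappa}$ times the transform of $\mathsf T_{j-1}$ in index $N-1$.

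It follows that for any sequence $(\beta_k)$, the transform of $\sum\beta_{N-j}\mathsf T_j$ has the form
\[
q^{N(N-1)/2+\kappa N}\sum_j\mu_{N-j}\,\sigma_j(x_1,\dots,x_N),
\]
where the $\sigma_j$ are the elementary symmetric functions and the $\mu_k$ do not depend on $N$. The claimed expressions also have this form. So it suffices to compare values, for every $N$, at the trivial representation $\alpha_i=q^{i-1+\kappa}$. Thus we must show that, for $N\geq1$,
\begin{equation}\label{eqn:Degrees}
\deg\mathsf B=0,\qquad\deg\mathsf A=h_Nh_{N-1},\qquad\deg\mathsf D=h_N^2.
\end{equation}

Counting isotropic subspaces and opposite Lagrangians gives
\[
\deg\mathsf T_j=\frac{q^{j(j-1)/2+(1-e)j}}{h_j}\cdot\frac{h_Nw_N}{h_{N-j}w_{N-j}}
\]
for $\bG_0$. For $\bG_1$, replace each $w_k$ by $w_{k+1}$. Put $\Phi(t)=\sum_jq^{j(j-1)/2+(1-e)j}t^j/h_j$, so that $\Phi(t)=(1-q^{1-e}t)\Phi(qt)$. By \eqref{eqn:Recursion}, the series $B(t)=\sum b_kt^k/(h_kw_k)$ satisfies $B(qt)=(1-q^{1-e}t)B(t)$. Hence $\Phi B=1$, which says $\deg\mathsf B=0$.

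For $i=0,1$, put $G_i(t)=\Phi(t)\sum_kd_kt^k/(h_kw_{k+i})$. The recursion \eqref{eqn:Recursion} and the relation $w_{k+1}=(1+q^{k+e})w_k$ give
\[
1-tG_1(t)=G_0(t)=G_1(t)+(q^e-qt)G_1(qt).
\]
Solving term by term, the coefficient of $t^N$ is $h_N/w_{N+1}$ in $G_1$ and $-h_{N-1}/w_N$ in $G_0$. Multiplying by $h_Nw_{N+1}$ and $-h_Nw_N$ respectively gives the rest of \eqref{eqn:Degrees}.
\end{proof}

We write $\theta_0(\mathsf A)$, $\theta_0(\mathsf B)$, $\theta_1(\mathsf D)$ for the eigenvalues on $\varphi_0$ and $\varphi_1$. By purity, $\theta_0(\mathsf B)\neq0$.

\section{Construction of ramified classes}
\subsection{Supersingular classes}
The uniformization trivializes $\LL_i$ on each $Z_\Lambda$. Weighting the $Z_\Lambda$ by a form therefore gives Hecke-equivariant maps
\[
\cl:\sh A(\LL_0)\to\sh V(\LL_0),\qquad\cl:\sh A(\LL_1)\to\h^{2s}(\sh Y_1,\LL_1(s)).
\]
Pushing forward $c_1(\omega)$ from the $Z_\Lambda$ inside the smooth locus gives a third,
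\[
\cl^\omega:\sh A(\LL_0)\to\h^{2r}_c(\sh Y_{0,\bar{\mathbb F}_\ell}-\Sigma,\LL_0(r))\to\h^{2r}(\sh Y_0,\LL_0(r)).
\]
The same maps exist for the dual coefficients. For $\varphi\in\sh A(\LL_0)$ and $\psi\in\sh A(\LL_0^*)$, Lemma~\ref{lem:Numbers} says
\begin{equation}\label{eqn:Gram}
\langle\cl\psi,\iota\cl\varphi\rangle=\nu(\mathsf B\varphi,\psi),\qquad\langle\cl\psi,\cl^\omega\varphi\rangle=\nu(\mathsf A\varphi,\psi).
\end{equation}

Put $y=\cl\varphi_1$, and let $\bar y$ be its class on $\bar Y_1$. The descent datum on $\sh N_1$ commutes with $\bG_1(F_\ell)$, and a self-dual lattice is determined by its stabilizer. So Frobenius preserves each $Z_\Lambda$, and $\phi\bar y=\bar y$.

The Shimura variety of $\bH$ and the invariant pairing define the diagonal class
\[
z\in\h^{2r+2s}\big(Y_0\times Y_1,\LL_0^*\boxtimes\LL_1^*(r+s)\big).
\]
As a correspondence, it is pullback along $\sh Y_0\to\sh Y_+$ or pushforward along $\sh Y_-\to\sh Y_0$. So $z_*y$ is defined in $\h^{2r}(\sh Y_0,\LL_0^*(r))$, and
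\begin{equation}\label{eqn:Period}
\langle\cl\varphi_0,z_*y\rangle=\nu\,\theta_1(\mathsf D)\,\sh P.
\end{equation}
Indeed, if $\tV_1=\tV_+$, each $Z_\Lambda$ in $\sh N_0$ is one of the cycles $Z_{\Lambda\oplus\langle u_+\rangle}$ in $\sh N_+$, and Lemma~\ref{lem:Numbers}(1) applies. If $\tV_1=\tV_-$, then $\cl\varphi_0$ pulls back to $\cl(\varphi_0|_{\bH})$ by \eqref{eqn:Restrict}, and the same lemma applies on $\sh Y_-$.

\begin{prop}\label{prop:Vertical}
Put $A=\dfrac{\theta_0(\mathsf A)}{\theta_0(\mathsf B)}\cl\varphi_0$. Then $\iota A=\cl^\omega\varphi_0$ in rational cohomology.
\end{prop}
\begin{proof}
We work in generalized $\theta_0$-eigenspaces over $L$. By \eqref{eqn:Absent} and the localization sequence, $\iota$ is an isomorphism on them. So the pairing in Lemma~\ref{lem:Node} is perfect, and $f$ is injective.

In case (O), also define $\cl^-$, using the $\bG_0(F_\ell)$-translates of the difference of the two components of one $Z_\Lambda$. Its image is orthogonal to those of $\cl$ and $\cl^\omega$. Its intersection matrix is $2\sum(-1)^jb_{r-j}\mathsf T_j$, whose transform is obtained from $2\hat{\mathsf B}$ by $x_i\mapsto-x_i$. Its eigenvalue is non-zero by purity.

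The target of $f$ is a space of automorphic forms on the definite group $\bG_0$. A representation $\pi'$ contributes to it through $(\pi'_\ell\otimes\Omega_x)^{K_x}$. If this is non-zero and $\pi'$ has eigenvalues $\theta_0$, then $\pi'_\ell$ is Iwahori-spherical with the parameter of $\pi_{0,\ell}$. So it is a constituent of the same principal series.

The maps $f\circ\cl$, and $f\circ\cl^-$ in case (O), are induced by $\nu$ local maps from the spherical line of $\pi_{0,\ell}$ to $(\pi_{0,\ell}\otimes\Omega_x)^{K_x}$. These are linearly independent, because their intersection matrix is non-degenerate. By Proposition~\ref{prop:Models}(4), they exhaust the multiplicity of $\Omega_x$ in the whole principal series. Thus no other constituent contributes, and the eigenspace in $\sh V(\LL_0)_L$ is spanned by the images of $\cl$ and $\cl^-$.

Write $\iota^{-1}\cl^\omega\varphi_0$ in these terms. Orthogonality removes the $\cl^-$ part, and \eqref{eqn:Gram} determines the rest.
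\end{proof}

\subsection{Reciprocity law}
Let $\breve Y$ be the generic fibre of $\sh Y_0$.

\begin{prop}\label{prop:Reciprocity}
There is a linear map $\lambda:\h^{2r}(\breve Y,\LL_0^*(r))\to L/\Or$ such that, for every Hecke operator $T$:
\begin{enumerate}
\item $\lambda(Tb)=\theta_0(T)\lambda(b)$ for every torsion class $b$;
\item $\lambda(Tz_*y)=\theta_0(T)\cdot\nu\,\dfrac{\theta_0(\mathsf A)\theta_1(\mathsf D)}{\theta_0(\mathsf B)}\,\sh P\pmod\Or$.
\end{enumerate}
\end{prop}
\begin{proof}
Represent the localization triangle for $\LL_0(r)$ by an exact sequence of torsion-free complexes
\[
0\to C_{\mathrm{supp}}\to C\to\breve C\to0.
\]
Choose cocycles $a\in C$ for $\cl^\omega\varphi_0$ and $A\in C_{\mathrm{supp}}\otimes L$. By Proposition~\ref{prop:Vertical}, $A-a=d\eta$ for some $\eta\in C\otimes L$. Then $\eta$ defines a class in $\h^{2r-1}(\breve Y,\LL_0(r)\otimes L/\Or)$. Its Bockstein is $-a|_{\breve Y}$, and its boundary along the special fibre is $A$ modulo $\Or$.

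Let $\lambda(b)$ be the trace of the boundary of $\eta\cup b\in\h^{4r-1}(\breve Y,L/\Or(2r))$. If $b$ extends to $\sh Y_0$, then $\lambda(b)=\langle A,b\rangle$ modulo $\Or$. Since $A$ is an eigenclass, \eqref{eqn:Period} gives (2).

The class $a$ is an eigenclass \emph{integrally}. So $(T-\theta_0(T))\eta$ has trivial Bockstein, and comes from rational cohomology. It therefore pairs to zero with torsion classes, which gives (1).
\end{proof}

\subsection{Galois cohomology classes}
Fix stable lattices $T_0\subseteq\rho_0$ and $T_1\subseteq\rho_1$. Put $T=T_0\otimes T_1$ and $W=\Hom(T,L/\Or)(1)$.

\begin{theorem}\label{thm:Classes}
Let $\ell$ run through a sequence of auxiliary primes whose Frobenius elements tend to an admissible element $\gamma$, in the Galois group of the maximal extension of $F$ unramified outside $S$. There are classes $\kappa_\ell\in\h^1(F',W)$ such that:
\begin{enumerate}
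\item $\kappa_\ell$ is unramified outside $S\cup\{\ell\}$;
\item for $v\mid p$, a bounded power of $p$ times $\kappa_\ell$ is orthogonal to $\h^1_f(F'_v,T)$;
\item the order of $\kappa_\ell|_{I_\ell}$ tends to infinity.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: limits.} We have $\phi\to\gamma'$ and $q\to q_\infty:=\varepsilon(\gamma')$. The operator $\rho_1(\gamma')$ has the eigenvalue $1$, and also $-1$ in case (O). By admissibility, $1$ is a simple eigenvalue of both $\rho_0(\gamma')$ and $\rho_1(\gamma')$. In case (O), $-1$ is not an eigenvalue of $\rho_0(\gamma')$. The eigenvalues of $\rho_0(\gamma')$ come in pairs with product $q_\infty$, so $q_\infty\neq1$.

By Proposition~\ref{prop:Satake}, $\theta_0(\mathsf B)\to0$, while $\theta_0(\mathsf A)$ and $\theta_1(\mathsf D)$ have non-zero limits. Also $m$ divides $q-1$, so it has bounded valuation. We discard finitely many $\ell$ when needed.

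\emph{Step 2: the Abel--Jacobi class.} Put $H=\h^{2r-1}(\bar Y_0,\LL_0^*(r))$ and $M=H/\mathrm{torsion}$. Let $U$ be the $\theta_1$-eigenspace of $\h^{2s}(\bar Y_1,\LL_1(s))$, multiplied by a bounded power of $p$ so as to be torsion-free. After scaling $\varphi_1$, we have $\bar y\in U$. By Assumption~\ref{ass}(3) and Lemma~\ref{lem:Isotypic}, $U_L$ is a sum of copies of $\rho_1$.

By Lemma~\ref{lem:Torsion} and the K\"unneth formula, $z'=(\Delta_0\otimes\Delta_1)^2z$ is geometrically trivial. Its Abel--Jacobi class gives
\[
\kappa\in\h^1(F',\Hom(U,H)).
\]
Let $j:\h^1(I_\ell,H)\to\h^{2r}(\breve Y,\LL_0^*(r))$ be the Hochschild--Serre map. Compatibility with products gives
\begin{equation}\label{eqn:HS}
j\big(\kappa|_{I_\ell}(\bar y)\big)=\pm z'_*y=\pm\theta_1(\Delta_1)^2\Delta_0^2\,z_*y.
\end{equation}

\emph{Step 3: discarding bad eigenvalues.} Let $\TT$ be the image of the Hecke algebra in $\End(M)\times\Or$, where the second component is $\theta_0$. Put $\mathfrak p=\ker\theta_0$. For a system of eigenvalues $\Pi$ of $\TT$, put $\sigma_\Pi=\rho_\Pi^*(1)$, and write $\sigma_0=\rho_0^*(1)$. By Chebotarev's theorem, the characteristic polynomials of the $\sigma_\Pi(g)$ are interpolated by a polynomial over $\TT$. Let $P(X)$ be the one for $g=\phi$.

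Fix elements $g_a$ whose images under $\sigma_0$ form a basis of $\End(\sigma_0)$. Put $\delta_1=\det(\tr(g_ag_b))\in\TT$. In the large monodromy case, let $\delta_2$ be the analogous determinant for $\Sym^6\sigma_0$; otherwise let $\delta_2=1$. In case (O), put $\delta_3=P(-q)$. In case (U), put $\delta_3=\sum_{a=0}^{m-1}\det(\tau)^a$, where $\tau$ generates tame inertia at $\ell$. Let $\delta=\delta_1\delta_2\delta_3$. By Step 1, both $\theta_0(\delta)$ and $\theta_0(P'(q))$ have bounded valuation.

Suppose $\Pi$ occurs in $M$ and $\Pi(\delta)\neq0$. Then $\sigma_\Pi$ is irreducible. In the large monodromy case $\Sym^6\sigma_\Pi$ is also irreducible, which forces large monodromy by Guralnick--Tiep \cite{GT}. So in either case the $\Pi$-eigenspace of $M_{\bar L}$ is a sum of copies of $\sigma_\Pi$. Moreover, $\Pi(P(q))=0$ by Proposition~\ref{prop:Galois}(3).

\emph{Step 4: ramification modulo $\mathfrak p$.} Identify $\h^1(I_\ell,M)$ with the coinvariants $M_{I_\ell}(-1)$. Let $b\in M_{I_\ell}$ be the image of $\kappa|_{I_\ell}(\bar y)$. As $\kappa$ is defined over $F'$ and $\phi\bar y=\bar y$, we have $\phi b=qb$. Put
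\[
\epsilon=\delta\cdot\frac{P(X)-P(q)}{X-q}\Big|_{X=\phi}.
\]
By Step 3, $(\phi-q)\epsilon=0$ on $M$. The inertia coinvariants of a pure representation of weight $-1$ have weights at least $-1$, whereas the eigenvalue $q$ has weight $-2$. So $\epsilon M_{I_\ell}$ is torsion.

The operator $\Delta_0$ defines a map $M\to H$. Consider the functional
\[
\mu:M_{I_\ell}\to L/\Or,\qquad\mu(x)=\lambda(j(\Delta_0\epsilon x)).
\]
It kills $\mathfrak pM_{I_\ell}$ by Proposition~\ref{prop:Reciprocity}(1). Since $\epsilon b=\delta P'(q)b$, equation \eqref{eqn:HS} and Proposition~\ref{prop:Reciprocity}(2) give
\[
\mu(b)=\pm\nu\,\theta_0\big(\Delta_0^3\delta P'(q)\big)\,\theta_1(\Delta_1)^2\,\frac{\theta_0(\mathsf A)\theta_1(\mathsf D)}{\theta_0(\mathsf B)}\,\sh P\pmod\Or.
\]
The numerator has bounded valuation, and the denominator tends to $0$. So the order of $b$ in $(M/\mathfrak pM)_{I_\ell}$ tends to infinity.

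\emph{Step 5: projection to $W$.} Cramer's rule gives $t_a(g)\in\TT$ such that $\delta_1g=\sum_at_a(g)g_a$ on $\sigma_\Pi$ whenever $\Pi(\delta_1)\neq0$. After multiplying by $\delta$, this identity holds on $M$. Hence, if $x\in\Or[\Gal_{F'}]$ satisfies $\sigma_0(x)=0$, then $\theta_0(\delta\delta_1)x$ kills $M/\mathfrak pM$.

Let $\bar M$ be the quotient of $M/\mathfrak pM$ by its $\theta_0(\delta\delta_1)$-torsion. It is a module over the fixed order $\sh R=\sigma_0(\Or[\Gal_{F'}])$. It is also a quotient of the lattice $M'=M/M[\delta]$. The order of $b$ in $\bar M$ still tends to infinity.

A functional $\bar M\to L/\Or$ which is injective on $\Or b$ defines an $\sh R$-linear map $\bar M\to\Hom(\sh R,L/\Or)$ with the same property. The target is isogenous to a power of $\Hom(T_0,L/\Or)(1)$. Likewise $U$ is isogenous to a power of $T_1$. Both isogenies are bounded. So suitable equivariant maps $T_1\to U$ and $\bar M\to\Hom(T_0,L/\Or)(1)$ carry $\kappa$ to a class $\kappa_\ell\in\h^1(F',W)$ satisfying (3).

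\emph{Step 6: local conditions.} The class $\kappa_\ell$ comes from the lattice $\Hom(U,M')$. Outside $S\cup\{\ell\}$, this lattice is unramified and pure of weight $-1$, so all its cohomology classes are unramified. This proves (1).

Let $v\mid p$. The extension defined by $\kappa$ is built from the cohomology of the complement of the support of $z'$, so it is de Rham \cite{DLLZ}. By Proposition~\ref{prop:Galois}(2), $\Hom(U,M')$ is semistable over a fixed finite extension $F''/F'_v$, with bounded Hodge--Tate weights. A de Rham extension of semistable representations is semistable.

Let $\sh H\subseteq\h^1(F'',W)$ consist of the images of classes of semistable extensions under all equivariant maps $T'\to W$, where $T'$ is a semistable lattice with weights in a fixed large interval. This is a cofinitely generated module, independent of $\ell$, which contains each $\kappa_\ell$. An element of its Tate module lifts to an extension of $\Or$ by $T^*(1)$. Each finite quotient of that extension is a subquotient of a semistable lattice with weights in the interval. By T.~Liu's theorem \cite{TLiu}, the extension is semistable.

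So a fixed power of $p$ carries $\sh H$ into the image of $\h^1_g(F'',V^*(1))$. The latter is orthogonal to $\h^1_e(F'',V)$, which equals $\h^1_f(F'',V)$ by purity. Multiplying by $[F'':F'_v]$ gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\gamma$ be admissible with $(\gamma-1)R\neq R$. By \S\ref{ss:Notation}, we may assume that it is non-trivial on $E_+$. Suppose that a cocycle $\mathfrak s$ represents a non-zero class in $\h^1_f(F,R)$.

Let $N\subseteq\Gal_F$ be the kernel of the action on $\Ind\rho_0$, $\Ind\rho_1$, $\mu_{p^\infty}$ and $EE_+$. The quotient is a $p$-adic Lie group. Its Lie algebra is reductive and acts semisimply on $R$, without invariants because $R$ has weight $-1$. So $\h^1(\Gal_F/N,R)=0$, and $\mathfrak s|_N\neq0$. Since $R$ is irreducible, $\mathfrak s(N)$ spans it. After multiplying $\gamma$ by an element of $N$, we may therefore assume that $\mathfrak s(\gamma)\notin(\gamma-1)R$.

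Use Shapiro's lemma and scale, to view $\mathfrak s$ in $\h^1_f(F',T)$. Then $\mathfrak s(\gamma')\notin(\gamma'-1)V$. This subspace has codimension one, so for some $t$,
\[
p^tT\subseteq\Or\,\mathfrak s(\gamma')+(\gamma'-1)T.
\]
By Chebotarev's theorem, choose auxiliary primes $\ell$ whose Frobenius elements tend to $\gamma$. By Nakayama's lemma, the same inclusion eventually holds with $\phi$ in place of $\gamma'$.

The residue of $\kappa_\ell$ at $\ell$ is a functional on $T/(\phi-1)T$. Up to sign, its value on $\mathfrak s(\phi)$ is the local Tate pairing $\langle\mathfrak s,\kappa_\ell\rangle_\ell$. By Theorem~\ref{thm:Classes}(3) and the inclusion above, the order of this pairing tends to infinity.

Outside $S\cup\{\ell\}$, both classes are unramified, so the local pairings vanish. Above $p$, they have bounded order by Theorem~\ref{thm:Classes}(2). At the other finite places of $S$, purity gives $\h^1(F'_v,V)=0$, so $\mathfrak s$ is locally torsion. At infinity, the pairings are killed by $2$. This contradicts the global reciprocity law $\sum_v\langle\mathfrak s,\kappa_\ell\rangle_v=0$. \qed

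\end{document}
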